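\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\hn}{\widehat{\mathfrak{n}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\hD}{\widehat{\mathcal{D}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\til}{\widetilde}

\begin{document}

\title[Representations in quantum higher Teichm\"uller theory]{Mapping class group representations in quantum higher Teichm\"uller theory via potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantum higher Teichm\"uller theory associates a projective unitary representation of the mapping class group to a punctured surface, a split simple adjoint group $G$, a parameter $\hbar>0$ and a central character. These representations were constructed from quantum dilogarithms by Fock and Goncharov, and for general $G$ by Goncharov and Shen. We show that all of them are square integrable. If $G$ has rank at least two and the surface is not the once-punctured torus, we show that each is the infinite multiple of the regular representation twisted by its cocycle. Thus the cocycle is a complete invariant, and the invariant observables form a factor of type ${\rm II}_\infty$. The proof rests on an operator inequality of McShane type for the Goncharov-Shen potentials.
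\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Quantization of higher Teichm\"uller spaces}

Let $\fS$ be an oriented surface of genus $g$ with $n\ge1$ punctures, where $3g-3+n>0$, and let $\Gamma$ be its pure mapping class group. Kashaev \cite{K98} and Chekhov and Fock \cite{CF} quantized the Teichm\"uller space of $\fS$, with a view to $3$-dimensional gravity. Fock and Goncharov \cite{FG06,FG09} extended the construction from ${\rm PGL}_2$ to ${\rm PGL}_N$, and Goncharov and Shen \cite{GS} to every split simple adjoint group $G$.

The theory has two parts. The first is an algebra of observables. An ideal triangulation $\Delta$ gives logarithmic coordinates with constant Poisson brackets, and monodromy functions are quantized as Laurent polynomials in their exponentials. For ${\rm PGL}_2$ this is done by the Bonahon-Wong quantum trace \cite{BW}, which Kim, L\^e and Son \cite{KLS} identified with Gabella's quantum holonomy.

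The second part is a Hilbert space with an action of $\Gamma$. Fix $\hbar>0$, and fix real values $\lambda$ for the logarithmic monodromy eigenvalues at the punctures. The coordinates then have a unique irreducible representation $\cH_\lambda$. Changes of triangulation are implemented by products of quantum dilogarithms, and one obtains unitary operators
$$
\pi(\gamma)=\pi_{G,\hbar,\lambda}(\gamma):\cH_\lambda\to\cH_\lambda,\qquad \pi(\gamma)\pi(\gamma')=\sigma(\gamma,\gamma')\,\pi(\gamma\gamma'),
$$
where $\sigma$ is a $2$-cocycle on $\Gamma$ with values in ${\rm U}(1)$.

\subsection{The Fock-Goncharov representations}

Fock and Goncharov compare $\pi$ with the Weil representation and with the principal series of a real Lie group \cite[\S1.1]{FG09}. Several of its features have been studied. For ${\rm PGL}_2$ these include the spectrum of a Dehn twist \cite{K00}, the behavior under cutting along a curve \cite{T}, and the cocycle \cite{FK,Kim,X}. For cutting in type $A$ see \cite{SS}, and for a construction of related representations from Liouville theory see \cite{BGKRX}.

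These works leave open what $\pi$ is as a representation of the whole group $\Gamma$. The question matters because $\Gamma$ is a gauge group in gravity. One wants to sum squared amplitudes over $\Gamma$ \cite{CEZ}, and to regard the $\Gamma$-invariant observables as a quantum moduli space \cite{CF,CEMR}. Classically the quotient makes sense because $\Gamma$ acts properly on higher Teichm\"uller spaces \cite{FG06,L}. We prove the quantum counterpart, and use it to identify $\pi$.

Let $\ell^2(\Gamma,\sigma)$ be the twisted regular representation, given by $\gamma\cdot e_{\gamma'}=\sigma(\gamma,\gamma')e_{\gamma\gamma'}$. A $\sigma$-representation is \emph{square integrable} if it embeds in $\ell^2(\Gamma,\sigma)\otimes\ell^2(\mathbb N)$. It then has a von Neumann dimension in $[0,\infty]$; see \cite{GHJ}. Let $\cD_\Delta\subset\cH_\lambda$ be the dense space of entire vectors for the coordinates of $\Delta$ (Def.\ref{def:realization}). It contains all Gaussians.

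\begin{theorem}[main theorem]\label{thm:main}
Let $G$ be a split simple adjoint group, let $\hbar>0$, and let $\lambda$ be arbitrary.
\begin{enumerate}
\item For all $\xi,\eta\in\cD_\Delta$ one has $\sum_{\gamma\in\Gamma}|\langle\pi(\gamma)\eta,\xi\rangle|^2<\infty$, and $\pi$ is square integrable.
\item If ${\rm rank}\,G\ge2$, the von Neumann dimension of $\pi$ is infinite. If moreover $(g,n)\neq(1,1)$, then
$$
\pi_{G,\hbar,\lambda}\;\cong\;\ell^2(\Gamma,\sigma)\otimes\ell^2(\mathbb N).
$$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $(g,n)\ne(1,1)$, and consider groups $G$ of rank at least two.
\begin{enumerate}
\item Two representations $\pi_{G,\hbar,\lambda}$ and $\pi_{G',\hbar',\lambda'}$ are projectively unitarily equivalent if and only if their cocycles are cohomologous.
\item The bounded operators commuting with $\pi(\Gamma)$ form a factor of type ${\rm II}_\infty$. In particular $\pi$ has no irreducible subrepresentation.
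\item Every mapping class of infinite order, for example every pseudo-Anosov class, acts with Lebesgue spectrum of infinite multiplicity.
\item The linear representation $\cH_\lambda\otimes\overline{\cH}_\lambda$ is equivalent to $\ell^2(\Gamma)\otimes\ell^2(\mathbb N)$. It is therefore independent of $G$, $\hbar$ and $\lambda$.
\end{enumerate}
\end{corollary}

\subsection{Surfaces with boundary, and proof}

We cut the surface along one arc at a time, so we must allow marked points on the boundary. At such a point $p$, Goncharov and Shen \cite{GS15,GS} define a \emph{potential} $W$ for each simple root. It is read off from the parallel transport around $p$. For ${\rm PGL}_2$ its quantum version is, up to a monomial, the quantum trace of a stated arc around $p$. We realize $W$ as a positive self-adjoint operator, and prove the inequality of quadratic forms
\begin{equation}\label{eq:intro}
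\sum_{b}\til W_b^{-1}\;\le\;W
\end{equation}
in Thm.\ref{thm:mcshane}. The sum is over all interior arcs $b$ starting at $p$, and $\til W_b$ is a potential at the other end of $b$ in the surface cut along $b$. By induction we deduce that, on a surface with boundary, vectors localized in different triangulations are almost orthogonal (Thm.\ref{thm:bordered}). This holds in every representation of the coordinates.

At a puncture the potential does not act on $\cH_\lambda$, because it does not commute with the monodromy eigenvalues. We let $\lambda$ vary along a line and take the Fourier transform of a matrix coefficient along this line. Inequality \eqref{eq:intro} gives exponential decay of the transform in one direction, and the symmetry $\gamma\mapsto\gamma^{-1}$ gives it in the other. This proves part (1) for every $\lambda$. For part (2) we find a direction in phase space along which all the estimates are uniform. Its construction needs a second simple root.

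Inequality \eqref{eq:intro} has classical models. McShane's identity \cite{McS} was extended to higher rank by Labourie and McShane \cite{LM}, and the idea of obtaining such series by splitting a Goncharov-Shen potential is due to Huang and Sun \cite{HS}. Using the series to pass from $\Gamma$ to a stabilizer is Mirzakhani's idea \cite{Mir}. Infinite dimension is the quantum analog of the infinite volume of higher moduli spaces observed in \cite{LM}. We do not prove a quantum identity refining \eqref{eq:intro}, and we do not compute $\sigma$.

\section{Quantum cluster charts}

\subsection{Realizations and mutations}

Inner products are linear in the first variable. For positive self-adjoint operators, $A\le B$ and the sum $A\dotplus B$ are understood in the sense of quadratic forms. If $A\le B$ and $A$ is injective, then $B^{-1}\le A^{-1}$.

\begin{definition}\label{def:realization}
Let $\fn$ be a finite dimensional real vector space with a skew form $\{\cdot,\cdot\}$. A \emph{realization} of $\fn$ on a separable Hilbert space $\cH$ assigns to each $v\in\fn$ a self-adjoint operator, also written $v$, such that $v\mapsto e^{iv}$ is strongly continuous and
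$$
e^{iu}e^{iv}=e^{-\pi i\hbar\{u,v\}}e^{i(u+v)}.
$$
Thus $[u,v]=2\pi i\hbar\{u,v\}$. A vector $\eta$ is \emph{entire} if $v\mapsto e^{iv}\eta$ extends to an entire function on $\fn\otimes\mathbb C$. A \emph{Laurent polynomial} is a finite linear combination of operators $e^v$, and the $v$ that occur are its \emph{exponents}.
\end{definition}

The entire vectors form a dense subspace $\cD$. It is preserved by every $e^v$ and is a core for every $e^v$.

Suppose that $\hn=\fn\oplus\RR y$ carries a skew form extending that of $\fn$. A realization of $\fn$ on $\cH$ gives a realization of $\hn$ on $L^2(\RR,d\theta;\cH)$ by
\begin{equation}\label{eq:extension}
u\mapsto u+\{y,u\}\theta\quad(u\in\fn),\qquad y\mapsto2\pi i\hbar\,\frac{d}{d\theta}.
\end{equation}
A product of continuous unitary functions of operators from $\fn$ then acts fiberwise, and strongly continuously in $\theta$. At $\theta=0$ it is the same product in the original realization. So an identity between such products holds in all realizations of $\fn$ once it holds in those that extend to $\hn$. By iteration, the same is true with any larger space in place of $\hn$.

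A \emph{seed} $\bs$ is a space $\fn$ as above with a basis $(x_k)$, divided into mutable and frozen vectors. Each mutable $x_k$ has a multiplier $d_k>0$, with $\varepsilon_{lk}:=d_k\{x_l,x_k\}\in\mathbb Z$ for all $l$. Classically the $e^{x_k}$ are coordinates on a torus, and mutation at $x_k$ is the change of coordinates
$$
x_k'=-x_k,\qquad x_l'=x_l+[\varepsilon_{lk}]_+x_k-\varepsilon_{lk}\log(1+e^{x_k})\quad(l\ne k),
$$
where $[a]_+=\max(a,0)$.

The quantum dilogarithm $\Phi^h$, for $h>0$, has the following properties \cite[\S4]{FG09}. It is meromorphic, has no zeros or poles in $|{\rm Im}\,z|<\pi(1+h)$, and tends to $1$ as ${\rm Re}\,z\to-\infty$, uniformly in horizontal strips. Moreover
\begin{gather}
\overline{\Phi^h(z)}\,\Phi^h(\bar z)=1,\qquad \Phi^h(z)\Phi^h(-z)={\rm const}\cdot e^{z^2/4\pi ih},\label{eq:inversion}\\
\Phi^h(z+\pi ih)=(1+e^z)\,\Phi^h(z-\pi ih).\label{eq:difference}
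\end{gather}
Put $\Phi_k=\Phi^{\hbar/d_k}$. A realization of $\bs$ yields a realization of the mutated seed on the same Hilbert space, namely
\begin{equation}\label{eq:mutation}
x_k'=-x_k,\qquad x_l'=\Phi_k(x_k)\,\big(x_l+[\varepsilon_{lk}]_+x_k\big)\,\Phi_k(x_k)^{-1}.
\end{equation}
After several mutations the new operators therefore have the form
\begin{equation}\label{eq:product}
UvU^{-1}\quad(v\in\fn),\qquad U=\Phi_{k_1}(z_1)\cdots\Phi_{k_N}(z_N),
\end{equation}
where the $z_m$ are linear combinations of the mutable operators of $\bs$.

\begin{theorem}[\cite{FG09}; see also \cite{GS,KN}]\label{thm:FG}
If a sequence of mutations followed by a relabeling returns a seed and its classical coordinates to themselves, then it returns the operators of every realization to themselves.
\end{theorem}

So a realization of one seed determines a realization of each seed in its mutation class.

\subsection{Operators of standard functions}

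Following \cite{GS}, call a classical function \emph{standard} if it is a Laurent polynomial in the coordinates of every seed, and a monomial $e^v$ in those of at least one seed.

\begin{lemma}\label{lem:standard}
Suppose that a standard function equals $e^v$ in $\bs$ and $e^{v'}$ in $\bs'$. Then $v=v'$ as operators, in every realization.
\end{lemma}

\begin{proof}
Put $n_k=d_k\{v',x'_k\}$ for mutable $k$. The function is still Laurent after mutation at $x_k'$, so $n_k\ge0$. By the separation formula \cite[Prop.3.13]{FZ}, its expression in $\bs$ is a monomial times $\prod_kF_k^{n_k}$. Here the $F_k$ are the $F$-polynomials, relative to $\bs$, of the cluster variables of $\bs'$.

Hence, if $n_k>0$, the $k$-th cluster variable of $\bs'$ is a Laurent monomial in those of $\bs$. Its exponents are nonnegative, by the Laurent phenomenon. Cao and Li \cite{CL} proved that a non-initial cluster variable has a nonzero nonnegative denominator vector. So this variable belongs to $\bs$. They also proved that the seeds containing a given set of cluster variables are connected by mutations fixing that set. We can thus go from $\bs'$ to $\bs$ by mutating only at indices with $n_k=0$; that the coordinates $x_l$ return together with the cluster is the synchronicity theorem \cite{N}.

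Along this path $v'$ commutes with each mutated operator, and the numbers $n_k$ do not change. So $v'$ remains a linear combination of the current coordinates, with the same coefficients in the classical and quantum settings. At the end this combination is $v$.
\end{proof}

A standard function thus has a well-defined \emph{operator} $e^v$, which is positive, self-adjoint and injective. The next lemma is a case of the theorem on Schwartz spaces in \cite{FG09}. We include a direct proof.

\begin{lemma}\label{lem:laurent}
In every seed $\bs$, the operator of a standard function is defined on the entire vectors of $\bs$ and acts on them as a Laurent polynomial. This polynomial does not depend on the realization, and all its exponents have the same frozen components as the defining monomial.
\end{lemma}

\begin{proof}
Write the operator as $Ue^vU^{-1}$, as in \eqref{eq:product}. By the quantum Laurent phenomenon \cite{BZ,GS}, the algebraic quantum mutations carry the defining monomial to a Laurent polynomial in every seed. Let $L$ be the one in $\bs$. It has the stated exponents. Since $\cD$ is a core for $e^v$, it suffices to show that
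\begin{equation}\label{eq:weak}
\langle L\xi,U\eta\rangle=\langle\xi,Ue^v\eta\rangle\qquad(\xi,\eta\in\cD).
\end{equation}

Replace every operator $x$ by $\rho x$ and $\hbar$ by $\rho^2\hbar$, where $\rho>0$. This does not change $\cD$. For complex $\rho$ near the positive axis, $\Phi^{\rho^2h}(\rho x)$ is holomorphic in $\rho$. It is also bounded in $x\in\RR$, locally uniformly in $\rho$, because it tends to $1$ at $-\infty$ and the Gaussian in \eqref{eq:inversion} does not depend on $\rho$. So both sides of \eqref{eq:weak} are real analytic in $\rho$, and we may take $\rho$ small.

Let $\cD^R$ be the space of $\eta$ for which $u\mapsto e^{iu}\eta$ extends holomorphically to $|{\rm Im}\,u|<R$. In the strip $|{\rm Im}\,x|<\pi/\rho$, the function $\Phi^{\rho^2h}(\rho x)$ is holomorphic and is $O(e^{|{\rm Re}\,x||{\rm Im}\,x|/2\pi h})$. Hence each factor of $U$ maps $\cD^{CR}$ into $\cD^R$ for $R<1/(C\rho)$, where $C$ is independent of $\rho$. For small $\rho$, all the vectors obtained by applying the factors of $U$ successively to $\eta$ therefore lie in $\cD^1$. The Laurent polynomials along the path have exponents of size $O(\rho)$. So they act on these vectors, and \eqref{eq:difference} moves them through the factors without meeting a pole. This is the algebraic mutation rule, and it gives $Ue^v\eta=LU\eta$. Finally, $L$ is symmetric, since mutations preserve the $*$-structure.
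\end{proof}

A \emph{chain} is a sequence $x_0,x_1,\dots,x_m$ of basis vectors, with $x_1,\dots,x_m$ mutable of a common multiplier $d$, such that $d\{x_{l-1},x_l\}=-1$ and all other brackets between them vanish. The case $m=1$ of the following lemma is a quadratic form version of a formula of Woronowicz \cite{Wo}.

\begin{lemma}\label{lem:chain}
Let $x_0,\dots,x_m$ be a chain, and suppose that $\sum_{l=0}^me^{x_0+\dots+x_l}$ is Laurent in every seed. Then this function is standard, and its operator is
$$
e^{x_0}\dotplus e^{x_0+x_1}\dotplus\dots\dotplus e^{x_0+\dots+x_m}.
$$
\end{lemma}

\begin{proof}
Mutate at $x_1$. The vectors $x_0',x_2',\dots,x_m'$ form a shorter chain. For $l\ge2$ the sum $x_0+\dots+x_l$ commutes with $x_1$, and so equals $x_0'+x_2'+\dots+x_l'$. Classically $e^{x_0'}=e^{x_0}+e^{x_0+x_1}$. By induction it remains to prove that
$$
\Phi e^{x_0}\Phi^{-1}=e^{x_0}\dotplus e^{x_0+x_1},\qquad \Phi=\Phi^h(x_1),\quad h=\hbar/d.
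$$

By the Stone-von Neumann theorem we may assume that $x_1=x$ and $x_0=-2\pi ih\,d/dx$ act on vector-valued functions on $\RR$. The domain of $e^{x_0/2}$ is the Hardy space $H^2$ of the strip $-\pi h<{\rm Im}\,z<0$, and $e^{x_0/2}f(x)=f(x-\pi ih)$. Also $x_0+x_1=Qx_0Q^{-1}$, where $Q=e^{x^2/4\pi ih}$.

On the closed strip, $|\Phi^{-1}|$ is comparable to $1+|Q^{-1}|$. Hence $f/\Phi\in H^2$ if and only if both $f$ and $f/Q$ lie in $H^2$, so the form domains agree. By \eqref{eq:inversion} and \eqref{eq:difference},
$$
|\Phi(x-\pi ih)|^{-2}=1+e^x=1+|Q(x-\pi ih)|^{-2},
$$
so the forms agree as well.
\end{proof}

\section{Quantum higher Teichm\"uller theory}

\subsection{Polygons and potentials}

Let $I$ index the simple roots of $G$, and define $l\mapsto l^*$ by $\alpha_{l^*}=-w_0\alpha_l$. For an oriented polygon $P$, let $\mathcal P_{G,P}$ be the Goncharov-Shen space of configurations of flags at the vertices, with a pinning on each side. The orientation distinguishes a \emph{first} and a \emph{second} side at each corner. We say that a corner $c'$ \emph{follows} $c$ if they are at the same vertex and the second side of $c$ is glued to the first side of $c'$.

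\begin{proposition}[\cite{GS}; see also \cite{IO,Sh}]\label{prop:GS}
The space $\mathcal P_{G,P}$ has a mutation class of seeds, invariant under rotations of $P$, with $|I|$ frozen vectors on each side. For a corner $c$, denote those on its first side by $f_{c,l}$ and those on its second side by $f'_{c,l}$, where $l\in I$. The following hold.
\begin{enumerate}
\item[(G1)] Given a triangulation of $P$ and a seed for each triangle, one obtains a seed for $P$ by amalgamation. That is, whenever $c'$ follows $c$, the vectors $f'_{c,l}$ and $f_{c',l}$ are replaced by their sum, which becomes mutable.
\item[(G2)] Each corner $c$ has functions $W_{c,l}$ and $K_{c,l}^{\pm1}$, which depend only on the pinnings of its two sides and are Laurent in every seed. If a diagonal splits $c$ into $c_1$ followed by $c_2$, then
$$
K_{c,l}=K_{c_1,l}K_{c_2,l},\qquad W_{c,l}=W_{c_1,l}+K_{c_1,l}W_{c_2,l}.
$$
\item[(G3)] A corner $c$ of a triangle and a reduced word for $w_0$ determine a seed. For each $l$ it contains vectors $x_0=f_{c,l},x_1,\dots,x_m=f'_{c,l}$, of which the intermediate ones are mutable. They share a multiplier, have the brackets of a chain, and satisfy
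$$
K_{c,l}=e^{x_0+\dots+x_m},\qquad W_{c,l}=e^{x_0}+e^{x_0+x_1}+\dots+e^{x_0+\dots+x_{m-1}}.
$$
\item[(G4)] If a side of a triangle is the first side of $c$ and the second side of $w$, then $f_{c,l}=f'_{w,l^*}$. In the seed given by $w$ and a reduced word ending in $l^*$, one has $W_{c,l}=e^{f_{c,l}}$.
\end{enumerate}
\end{proposition}

To recall where these formulas come from, write the element of the Borel subgroup that carries the first pinning at $c$ to the second as $u\cdot t$, with $u$ unipotent and $t$ in the Cartan subgroup. Then $K_{c,l}=\alpha_l(t)$, and $W_{c,l}$ is the $\alpha_l$-component of $u$. These elements multiply under gluing, which gives the formulas in (G2). Those in (G3) come from factoring $u\cdot t$ along the reduced word. The potential at an adjacent corner is read off from the last factor, which gives (G4).

\begin{lemma}\label{lem:k}
In every seed $K_{c,l}$ is a monomial $e^{k_{c,l}}$, and the operator $k_{c,l}$ is unchanged by mutations. Its bracket with a basis vector vanishes unless that vector is frozen and lies on a side of $c$. If $c$ and $c'$ are corners of triangles, then
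\begin{equation}\label{eq:cancel}
\{k_{c,l},f'_{c,l'}\}+\{k_{c',l},f_{c',l'}\}=0\qquad(l,l'\in I).
\end{equation}
\end{lemma}

\begin{proof}
A monomial that stays Laurent together with its inverse after mutation at $x_k$ must commute with $x_k$. So $k_{c,l}$ commutes with all mutable vectors. A frozen vector on a side away from $c$ becomes part of a mutable vector when a triangle is glued to that side, so it also commutes with $k_{c,l}$. For \eqref{eq:cancel}, glue two triangles so that $c'$ follows $c$, and apply the same observation to $k_{c,l}+k_{c',l}$.
\end{proof}

\subsection{Quantum charts of a surface}

From now until \S\ref{sec:final}, $\fS$ is any triangulable oriented marked surface. It may be disconnected, and it may have boundary, with at least one marked point on each boundary component. Its mapping class group $\Gamma$ fixes the boundary and the punctures pointwise.

By a \emph{triangulation} $\Delta$ we mean an ideal triangulation together with a seed for each triangle. Self-folded triangles are allowed. Let $\til\fn_\Delta$ be the orthogonal direct sum of the spaces of these seeds. Let $\fn_\Delta\subset\til\fn_\Delta$ be spanned by the mutable vectors of the triangles and the sums $f'_{c,l}+f_{c',l}$ across internal edges.

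A \emph{move} is either a mutation inside one triangle, or a flip. By (G1), a flip is a sequence of mutations of the seed of a quadrilateral. Moves act on realizations of $\fn_\Delta$ by \eqref{eq:mutation}, applied in the triangle or quadrilateral. For a sum across a side of this polygon, one adds the linear terms $[\varepsilon]_+x_k$ contributed by its two summands.

A realization of one $\fn_\Delta$ thus gives a realization, or \emph{chart}, for every triangulation. It does not depend on the moves used. Indeed, the flip graph is connected, and its cycles are generated by squares and pentagons \cite[\S3]{FST}. So every closed sequence of moves is a consequence of two kinds of relations. Moves in polygons with disjoint interiors commute, because their mutable operators do. A closed sequence inside one triangle, quadrilateral or pentagon is trivial by Thm.\ref{thm:FG} when the realization extends to $\til\fn_\Delta$, and hence always, by the remark after \eqref{eq:extension}. This is the construction of \cite{FG09,GS}.

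We write $\cD_\Delta$ for the entire vectors of the chart $\Delta$. A mapping class $\gamma$ identifies $\fn_\Delta$ with $\fn_{\gamma\Delta}$. For $v\in\fn_\Delta$ we write $v^\gamma$ for the corresponding operator of the chart $\gamma\Delta$.

Suppose that $\fS$ has no boundary. The radical of $\fn_\Delta$ is spanned by the Casimirs
\begin{equation}\label{eq:casimir}
\sum_{c\text{ at }p}k_{c,l}\qquad(p\text{ a puncture},\ l\in I);
\end{equation}
see \cite{FG09,GS}. These operators are unchanged by moves. By definition $\cH_\lambda$ is the irreducible realization in which they have the values $\lambda$. By the Stone-von Neumann theorem there is a unitary $\pi(\gamma)$, unique up to a phase, with
$$
\pi(\gamma)\,v\,\pi(\gamma)^{-1}=v^\gamma\qquad(v\in\fn_\Delta).
$$

\section{The quantum McShane inequality}

\subsection{Transport operators}

Fix $j\in I$ and a marked point $p$. If $p$ is a puncture, we lift corners at $p$ and arcs starting at $p$ to the universal cover of a small circle around $p$, and we denote the deck transformation by $b\mapsto b+1$. In all cases the oriented arcs starting at $p$ are linearly ordered, for instance by representing them as geodesics. We choose the direction of this order so that a corner is the interval from its first side to its second side. In this subsection and the next we omit the index $j$ from $f_c,f'_c,k_c$.

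For $u\in\fn_\Delta$, let $u_c\in\til\fn_\Delta$ be its component along the vectors $f_{c,l}$, $l\in I$. Put
$$
\beta_c(u)=\{f_c,u\}-\{k_c,u_c\}.
$$
If $c'$ follows $c$, then $k_c-f_c+f_{c'}\in\fn_\Delta$. Lem.\ref{lem:k} gives $\{k_c,u\}=\{k_c,u_c\}-\{k_{c'},u_{c'}\}$, and therefore
$$
\beta_{c'}(u)-\beta_c(u)=\{k_c-f_c+f_{c'},u\}.
$$
This makes the following definition consistent.

\begin{definition}\label{def:transport}
Let $\hn_\Delta$ be the one-dimensional extension of $\fn_\Delta$ by elements $y_c$, one for each corner $c$ at $p$, subject to
\begin{equation}\label{eq:transport}
y_{c'}-y_c=k_c-f_c+f_{c'}\ \text{ if $c'$ follows $c$},\qquad\{y_c,u\}=\beta_c(u)\ \text{ for }u\in\fn_\Delta.
\end{equation}
In a realization of $\hn_\Delta$, the $y_c$ are called \emph{transport operators of type $j$ at $p$}. We write $\hD_\Delta$ for the space of entire vectors of such a realization.
\end{definition}

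Moves act on these extended realizations as follows. The definition of $\beta_c$ and \eqref{eq:transport} also make sense when one cell of the decomposition is a quadrilateral. By (G2) they are compatible with subdividing it, where $y_c=y_{c_1}$ if $c$ splits into $c_1$ followed by $c_2$. If $c$ is a corner of the polygon in which we mutate, then $y_c$ has the same brackets with its mutable vectors as $f_c$, and we mutate $y_c$ exactly as $f_c$. The other $y_c$ commute with these vectors and are left unchanged.

Since the $k_c$ are invariant under mutation, \eqref{eq:transport} is preserved. Each of the generating relations between moves fixes some edge at $p$. So Thm.\ref{thm:FG} shows, as before, that the extended charts do not depend on the moves used.

\subsection{Corner operators}

Fix a realization of $\hn_\Delta$. By (G3) and Lem.\ref{lem:chain}, $W_{c,j}$ is standard. It involves only $f_c$ and the mutable vectors of the triangle of $c$.

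\begin{definition}
The \emph{corner operator} $h_c$ is the operator of $W_{c,j}$, in the realization where $y_c$ takes the place of $f_c$.
\end{definition}

By Lem.\ref{lem:standard}, $h_c$ does not depend on the seed of its triangle. It is also unaffected by moves outside that triangle. By Lem.\ref{lem:laurent}, it acts on $\hD_\Delta$ as a Laurent polynomial whose exponents have the form
\begin{equation}\label{eq:exponents}
y_c+(\text{a combination of mutable vectors of the triangle of }c).
\end{equation}

\begin{lemma}[additivity]\label{lem:add}
If a flip splits the corner $c$ into $c_1$ and $c_2$, then $h_c=h_{c_1}\dotplus h_{c_2}$.
\end{lemma}

\begin{proof}
Work in the quadrilateral of the flip, with $y_c$ in place of $f_c$. By (G1) and (G2), $h_c$ is the operator of the standard function $W_{c,j}$ of the quadrilateral. Now use the triangulation after the flip, with seeds as in (G3) for $c_1$ and $c_2$. The two sequences in (G3) join through $f'_{c_1}+f_{c_2}$, and by (G2) the function $W_{c,j}$ is the sum associated with the resulting chain. By \eqref{eq:transport}, its terms are those of $h_{c_1}$ followed by those of $h_{c_2}$. Apply Lem.\ref{lem:chain} to all three sums, and use Lem.\ref{lem:standard}.
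\end{proof}

If $p$ lies on the boundary, the \emph{potential} $W$ is the form sum of the $h_c$ over all corners at $p$. By Lem.\ref{lem:add}, it does not depend on the triangulation. It is positive and injective, and it acts on $\hD_\Delta$ as the sum of the Laurent polynomials of the $h_c$.

\subsection{The potential at the far end of an arc}

Let $b$ be an oriented internal edge of $\Delta$ starting at $p$. Let $c$ be the corner with first side $b$ at its initial point, and let $w$ be the corner of the same triangle at its terminal point. Let $\fS_b$ be $\fS$ cut along $b$. Our realization restricts to a realization for $\fS_b$. In $\fS_b$ the corner $w$ is the last corner at a boundary marked point $\til p$. Put
\begin{equation}\label{eq:ytilde}
\til y_w=-y_c+\big(f_{w,j^*}+f'_{w,j^*}-k_{w,j^*}\big).
\end{equation}
The expression in parentheses is a combination of mutable vectors of the triangle.

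For $u$ in the space associated with $\fS_b$ we have $u_c=0$. So (G4) and Lem.\ref{lem:k} give
$$
\{\til y_w,u\}=\{f_{w,j^*}-k_{w,j^*},u\}=\{f_{w,j^*},u\}-\{k_{w,j^*},u_w\}.
$$
Thus $\til y_w$ determines, by \eqref{eq:transport}, transport operators of type $j^*$ at $\til p$ in $\fS_b$. Formula \eqref{eq:ytilde} is preserved by the moves of $\fS_b$, because $y_c$ and $\til y_w$ mutate like $f'_{w,j^*}$ and $f_{w,j^*}$.

\begin{definition}
Let $\til W_b$ be the potential at $\til p$ defined by these transport operators.
\end{definition}

It depends only on $b$, and not on the triangulation containing $b$.

\begin{lemma}\label{lem:gap}
For every triangulation containing $b$, one has $\til W_b^{-1}\le h_c$.
\end{lemma}

\begin{proof}
Use the seed of (G4), in which $h_c=e^{y_c}$. Let $x_0,\dots,x_m$ be the sequence in (G3) for $w$ and $j^*$. By Lem.\ref{lem:chain}, the corner operator of $w$ is the form sum of the $e^{\til y_w+x_1+\dots+x_l}$ for $0\le l<m$. By \eqref{eq:ytilde}, its last term is $e^{-y_c}$. Hence $h_c^{-1}\le\til W_b$, and we take inverses.
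\end{proof}

\begin{theorem}[quantum McShane inequality]\label{thm:mcshane}
Let $a^-<a^+$ be edges of $\Delta$ starting at $p$, and let $W$ be the form sum of the corner operators of $\Delta$ between them. For every $\zeta$ in the domain of $W^{1/2}$,
$$
\sum_{a^-<b<a^+}\big\|\til W_b^{-1/2}\zeta\big\|^2\le\big\|W^{1/2}\zeta\big\|^2,
$$
where $b$ runs through all oriented arcs of $\fS$ starting at $p$ in this interval.
\end{theorem}

\begin{proof}
We use Mosher's combing procedure \cite{Mos}. Suppose that $b$ starts strictly inside a corner $c$ of a triangle $\tau$, and put $b$ in minimal position. Then $b$ first crosses the side opposite to $c$. This side is internal. It is not the doubled side of a self-folded triangle, since $b$ would then spiral around the enclosed puncture. So it can be flipped, and the flip splits $c$.

Either $b$ is the new edge, or it starts inside one of the two new corners, and we repeat. This process terminates. To see it, let $\tau'$ be the other triangle before the flip, and let $\tau''$ be the new triangle not containing the initial segment of $b$. Every segment of $b$ in the quadrilateral meets $\tau'$, since otherwise it would cross the initial segment. Each meets $\tau''$ at most once, and the initial segment misses $\tau''$. So the number of segments of $b$ in triangles other than the one where it starts decreases at each step.

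Now take finitely many arcs $b$ in the interval. Start with the corners of $\Delta$ between $a^-$ and $a^+$. As long as one of the corners has one of these arcs strictly inside it, split that corner by a flip in its own triangulation. We obtain a finite partition of the interval into corners of various triangulations. By Lem.\ref{lem:add}, the form sum of their operators is $W$. Each of the given arcs is the first side of one of these corners, and different arcs give different corners. Lem.\ref{lem:gap} finishes the proof.
\end{proof}

\section{Almost orthogonality of the charts}

\subsection{Statement}

For a finite set $V\subset\fn_\Delta$ and a finitely supported family $\eta=(\eta_\gamma)_{\gamma\in\Gamma}$ with $\eta_\gamma\in\cD_{\gamma\Delta}$, put
$$
|\eta|_V^2=\sum_{\gamma\in\Gamma}\sum_{v\in V}\big\|e^{v^\gamma}\eta_\gamma\big\|^2.
$$
We use the same notation for $V\subset\hn_\Delta$ and $\eta_\gamma\in\hD_{\gamma\Delta}$. We will bound $\|\sum_\gamma\eta_\gamma\|$ by such a norm. For part (2) of the main theorem we also need to control which exponents $v$ occur.

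\begin{definition}\label{def:height}
A \emph{cutting sequence} is a sequence $a_1,\dots,a_N$ of oriented internal edges of $\Delta$ that cuts $\fS$ into unpunctured polygons, such that each $a_k$ starts on the boundary of the surface cut along $a_1,\dots,a_{k-1}$. If $\fS$ is connected and has no boundary, $a_1$ is allowed to start at a puncture.

A \emph{height function} is a family of numbers $H_l(c)\le0$, indexed by $l\in I$ and the (unlifted) corners of $\Delta$, for which there is a linear form $\delta$ on $\fn_\Delta$ that vanishes on the mutable vectors of all triangles and satisfies
\begin{equation}\label{eq:height}
\delta(f'_{c,l}+f_{c',l})=H_l(c')-H_l(c)\qquad\text{whenever $c'$ follows $c$}.
\end{equation}
It is \emph{adapted} to the cutting sequence if $H_j(c_k)=H_{j^*}(w_k)=0$ for all $k$. Here $c_k$ is the corner with first side $a_k$ at its initial point, and $w_k$ is the corner of the same triangle at its terminal point.
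\end{definition}

Cutting sequences exist if $\fS$ is connected or if each component has boundary: list all internal edges in a suitable order. The height function $H=0$, with $\delta=0$, is always adapted.

\begin{theorem}\label{thm:bordered}
Suppose that every component of $\fS$ has boundary. Fix a cutting sequence and an adapted height function. There are a constant $C$ and a finite set $V\subset\fn_\Delta$, with $\delta\le0$ on $V$, such that in every realization
\begin{equation}\label{eq:AO}
\Big\|\sum_{\gamma\in\Gamma}\eta_\gamma\Big\|\le C\,|\eta|_V
\end{equation}
for all finitely supported families $\eta_\gamma\in\cD_{\gamma\Delta}$.
\end{theorem}

Suppose that unitaries $\pi(\gamma)$ implement the maps $v\mapsto v^\gamma$. Then \eqref{eq:AO} and duality give
$$
\sum_\gamma|\langle\pi(\gamma)\eta,\zeta\rangle|^2\le C_\eta\|\zeta\|^2
$$
for every $\eta\in\cD_\Delta$ and every vector $\zeta$. So the representations associated with surfaces with boundary are square integrable too.

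\subsection{Cutting along one arc}

In this subsection $\fS$ is either as in Thm.\ref{thm:bordered}, or connected without boundary. Let $a=a_1$ start at $p$, and take a realization of $\hn_\Delta$ with transport operators of type $j$ at $p$. If $p$ is on the boundary, let $W$ be its potential.

If $p$ is a puncture, fix a lift of $a$, and let $W$ be the form sum of the corner operators between $a-1$ and $a+1$. For each $\gamma\in\Gamma$, choose any lift of its action on arcs at $p$ such that
\begin{equation}\label{eq:lift}
a-1<\gamma a<a+1.
\end{equation}
This defines $v^\gamma$ for $v\in\hn_\Delta$.

By \eqref{eq:transport} and \eqref{eq:height}, the form $\delta$ extends to $\hn_\Delta$ by $\delta(y_c)=H_j(c)$. Put $y=y_{c_1}$, so that $\delta(y)=0$. Then \eqref{eq:ytilde} gives $\delta(\til y_{w_1})=0=H_{j^*}(w_1)$. Hence $\delta(\til y_w)=H_{j^*}(w)$ for every corner $w$ at $\til p$. In view of \eqref{eq:exponents},
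\begin{equation}\label{eq:nonpositive}
\delta\le0\ \text{ on all exponents of $W$ and of $\til W_a$ in the chart }\Delta.
\end{equation}

\begin{lemma}\label{lem:step}
Assume Thm.\ref{thm:bordered} for $\fS_a$, with the cutting sequence $a_2,\dots,a_N$ and the same heights. There are $C$ and a finite set $V\subset\hn_\Delta$ with $\delta\le0$ on $V$, both independent of the realization, such that
$$
\Big|\Big\langle\sum_\gamma\eta_\gamma,\zeta\Big\rangle\Big|\le C\,|\eta|_V\,\|W^{1/2}\zeta\|
$$
for all finitely supported families $\eta_\gamma\in\hD_{\gamma\Delta}$ and all $\zeta$ in the domain of $W^{1/2}$.
\end{lemma}

\begin{proof}
For each arc $b$, put $\xi_b=\sum_{\gamma a=b}\eta_\gamma$. The elements $\gamma$ in this sum lie in one coset $\gamma_0\Gamma_a$ of the stabilizer of the oriented arc $a$. This stabilizer is the mapping class group of $\fS_a$. So the hypothesis, applied to the realization $v\mapsto v^{\gamma_0}$, bounds $\|\xi_b\|$.

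The operator $\til W_b$ is the same in all the charts $\gamma\Delta$ with $\gamma a=b$. In each of them it is given by the Laurent polynomial that gives $\til W_a$ in $\Delta$. So the hypothesis also bounds the norm of $\til W_b\xi_b=\sum_{\gamma a=b}\til W_b\eta_\gamma$. Let $V_a$ be the set provided by the hypothesis. Let $V$ consist of $V_a$ and its translates by the exponents of $\til W_a$. Then $\delta\le0$ on $V$ by \eqref{eq:nonpositive}, and
$$
\sum_b\|\til W_b^{1/2}\xi_b\|^2\le\sum_b\big(\|\xi_b\|^2+\|\til W_b\xi_b\|^2\big)\le C^2|\eta|_V^2.
$$
Finally $|\langle\xi_b,\zeta\rangle|\le\|\til W_b^{1/2}\xi_b\|\,\|\til W_b^{-1/2}\zeta\|$. Sum over $b$, and apply the Cauchy-Schwarz inequality and Thm.\ref{thm:mcshane}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bordered}}

We use induction on $N$. If $N=0$ then $\Gamma$ is trivial, and we take $V=\{0\}$. Let $N\ge1$, and assume first that the realization extends to $\hn_\Delta$.

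Lem.\ref{lem:step} bounds the norm of $W^{-1/2}\sum\eta_\gamma$. Since $p$ is on the boundary, $W$ is given by the same Laurent polynomial in every chart $\gamma\Delta$. So the lemma also applies to the family $(W\eta_\gamma)$. Enlarging $V$ by means of \eqref{eq:nonpositive}, we obtain
\begin{equation}\label{eq:twosided}
\Big\|W^{\pm1/2}\sum_\gamma\eta_\gamma\Big\|\le C|\eta|_V\qquad(\eta_\gamma\in\hD_{\gamma\Delta}),
\end{equation}
still with $V\subset\hn_\Delta$ and $\delta\le0$ on $V$.

We next remove $y$ from the exponents. Let $\eta_\gamma\in\cD_{\gamma\Delta}$ and $\chi(x)=\pi^{-1/2}e^{-x^2}$. For $t\in\RR$ put
$$
\eta_\gamma^t=\chi(y^\gamma-t)\,\eta_\gamma\in\hD_{\gamma\Delta},\qquad F_t=\sum_\gamma\eta^t_\gamma.
$$
Then $\sum_\gamma\eta_\gamma=\lim_{T\to\infty}\int_{-T}^TF_t\,dt$. Subtracting $t$ from every transport operator gives another realization of $\hn_\Delta$, whose potential is $e^{-t}W$. In that realization \eqref{eq:twosided} reads
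$$
\|(e^{-t}W)^{\pm1/2}F_t\|\le m_t,\qquad m_t^2=C^2\sum_\gamma\sum_{u+\kappa y\in V}\big\|e^{u^\gamma+\kappa(y^\gamma-t)}\eta^t_\gamma\big\|^2,
$$
where $u\in\fn_\Delta$ and $\kappa\in\RR$. For $t\le t'$ it follows that
$$
|\langle F_t,F_{t'}\rangle|\le\|W^{1/2}F_t\|\,\|W^{-1/2}F_{t'}\|\le e^{-|t-t'|/2}m_tm_{t'}.
$$
Schur's test gives $\|\sum_\gamma\eta_\gamma\|^2\le4\int m_t^2\,dt$.

The commutation relations give $e^{u+\kappa(y-t)}\chi(y-t)=\chi_{u,\kappa}(y-t)\,e^u$ on $\cD_\Delta$, where $\chi_{u,\kappa}$ is a constant multiple of a complex translate of $\chi$. By the spectral theorem,
$$
\int\big\|e^{u^\gamma+\kappa(y^\gamma-t)}\eta_\gamma^t\big\|^2dt=\|\chi_{u,\kappa}\|^2_{L^2(\RR)}\,\big\|e^{u^\gamma}\eta_\gamma\big\|^2.
$$
This proves \eqref{eq:AO} with the set of these $u$ in place of $V$. Since $\delta(y)=0$, we have $\delta(u)\le0$ for each of them.

Finally, take an arbitrary realization of $\fn_\Delta$, and extend it by \eqref{eq:extension}. Let $U_\gamma(\theta)$ be the fiber of the product \eqref{eq:product} that leads from $\Delta$ to $\gamma\Delta$. Write $\eta_\gamma=U_\gamma(0)\eta_\gamma'$ with $\eta'_\gamma\in\cD_\Delta$. Apply the case just proved to the vectors $\psi(\theta)U_\gamma(\theta)\eta'_\gamma$, where $\psi\in L^2(\RR)$ is a unit vector of compact support. As the support shrinks to $\{0\}$, strong continuity gives \eqref{eq:AO} for the original realization. \qed

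\section{Proof of the main theorem}\label{sec:final}

Now $\fS$ is again connected and without boundary, and $3g-3+n>0$.

\subsection{A nontrivial height function}

\begin{lemma}\label{lem:height}
If ${\rm rank}\,G\ge2$, there are a triangulation, a cutting sequence and an adapted height function with $\delta\ne0$.
\end{lemma}

\begin{proof}
We first choose arcs $a_1,\dots,a_N$ cutting $\fS$ into a disc, and a simple closed curve $\mu$, neither contractible nor peripheral, that crosses their union exactly once. If $g\ge1$, take $2g$ standard loops at one puncture and arcs from it to the other punctures, and let $\mu$ be dual to one of the loops. If $g=0$, join the punctures $p_1,\dots,p_n$ consecutively, and let $\mu$ surround $p_1$ and $p_2$. Extend the arcs to a triangulation and put $\mu$ in minimal position. Orient $\mu$ so that, where it crosses $a_k$, it enters the side containing $c_k$ and $w_k$.

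Let $n_+(c)$ count the segments of $\mu$ that cut off the corner $c$ and run from its first side to its second. Let $n_-(c)$ count those running the other way. Choose $j_0\in I\setminus\{j\}$, and let $\nu_l$ be $1$ for $l=j_0$ and $0$ otherwise. Put
$$
H_l(c)=-\nu_l\,n_+(c)-\nu_{l^*}\,n_-(c).
$$

Consider an edge. Let $c'$ follow $c$ at one end, and let $w'$ follow $w$ at the other. Thus $c'$ and $w$ lie on one side of the edge, and $c$ and $w'$ on the other. Counting the crossings of the edge in each direction gives
$$
n_\pm(c')+n_\mp(w)=n_\pm(c)+n_\mp(w').
$$
Hence $H_l(c')-H_l(c)=H_{l^*}(w')-H_{l^*}(w)$. By (G4), the two ends of the edge therefore prescribe the same values in \eqref{eq:height}. So $H$ is a height function.

If $\mu$ misses $a_k$, then $n_\pm(c_k)=n_\pm(w_k)=0$. If it crosses $a_k$, then $n_-(c_k)=n_+(w_k)=0$ by the choice of orientation. Since $\nu_j=0$, the function $H$ is adapted.

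At every puncture some corner has $n_+=n_-=0$, for otherwise the innermost segments would form a peripheral component of $\mu$. Also $H_l(c)<0$ for some $l$ and $c$. So some $H_l$ is not constant around a puncture, and $\delta\neq0$.
\end{proof}

\subsection{Matrix coefficients}

Fix $\Delta$, a cutting sequence and an adapted height function. By \eqref{eq:height}, $\delta$ vanishes on the Casimirs \eqref{eq:casimir}. So $\delta=\{u_0,\cdot\}$ for some $u_0\in\fn_\Delta$. The unitary $Z=e^{iu_0/2\pi\hbar}$ on $\cH_\lambda$ satisfies $Z^{-1}vZ=v+\delta(v)$.

\begin{proposition}\label{prop:coeff}
For $\xi,\eta\in\cD_\Delta\subset\cH_\lambda$ there is a constant $C$ such that
\begin{equation}\label{eq:coeff}
\sum_{0\le m,m'<M}\ \sum_{\gamma\in\Gamma}\big|\langle\pi(\gamma)Z^m\eta,Z^{m'}\xi\rangle\big|^2\le CM.
\end{equation}
Here $M=1$ if $\delta=0$, and $M\ge1$ is arbitrary if $\delta\ne0$.
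\end{proposition}

\begin{proof}
Extend the realization to $L^2(\RR;\cH_\lambda)$ by \eqref{eq:extension}, with $y=y_{c_1}$. Choose lifts as in \eqref{eq:lift}. By Thm.\ref{thm:bordered}, the hypothesis of Lem.\ref{lem:step} holds.

\emph{Step 1: a family of intertwiners.} By \eqref{eq:product}, $v^\gamma=U\,T(v)\,U^{-1}$, where $U$ is a product of quantum dilogarithms and $T$ is a linear automorphism of $\hn_\Delta$. The map $T$ preserves the skew form and $\fn_\Delta$, and it fixes the Casimirs. Also $T(y)=y+u$ for some $u\in\fn_\Delta$. Let $B$ be a unitary on $\cH_\lambda$ implementing the restriction of $T$ to $\fn_\Delta$. Put
$$
\Pi_\gamma(\theta)=U(\theta)\,\exp\Big(\frac{i}{2\pi\hbar}\big(\theta u+\tfrac12\{y,u\}\theta^2\big)\Big)\,B,
$$
where $u$ acts on $\cH_\lambda$. The commutation relations show that the fiberwise operator $\Pi_\gamma$ satisfies $\Pi_\gamma v\Pi_\gamma^{-1}=v^\gamma$ for all $v\in\hn_\Delta$. Its fibers are strongly continuous, and $\Pi_\gamma(0)=\pi(\gamma)$ up to a phase. In the same sense $\Pi_\gamma^{-1}$ implements the inverse of the lift of $\gamma$. These inverses are lifts of the elements $\gamma^{-1}$, and they again satisfy \eqref{eq:lift}.

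\emph{Step 2: decay in one direction.} Put $\hat\eta(\theta)=e^{-\theta^2}\eta$ and $\hat\xi(\theta)=e^{-\theta^2}\xi$. These vectors lie in $\hD_\Delta$. Let $Z$ act by the same operator on every fiber. Since $\delta(y)=0$, we have $Z^{-1}vZ=v+\delta(v)$ for all $v\in\hn_\Delta$. If $\delta(v)\le0$, we claim that
\begin{equation}\label{eq:translates}
\Big\|e^v\sum_{0\le m<M}s_mZ^m\hat\eta\Big\|^2=\Big\|\sum_{m}s_me^{m\delta(v)}Z^me^v\hat\eta\Big\|^2\le C_v\sum_m|s_m|^2
\end{equation}
for all scalars $s_m$. This is clear for $M=1$. If $\delta\ne0$, choose $v_0$ with $\delta(v_0)=-1$. For every entire vector $\zeta$ and $m\ge0$,
$$
|\langle Z^m\zeta,\zeta\rangle|=|\langle e^{v_0}Z^m\zeta,e^{-v_0}\zeta\rangle|\le e^{-m}\|e^{v_0}\zeta\|\,\|e^{-v_0}\zeta\|.
$$
So the Gram matrix of the $Z^m\zeta$ is a bounded operator, and \eqref{eq:translates} follows. By \eqref{eq:nonpositive}, the norms $\|WZ^{m'}\hat\xi\|$ are bounded for $m'\ge0$, and hence so are the norms $\|W^{1/2}Z^{m'}\hat\xi\|$.

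Let $R_t$ be multiplication by $e^{-it\theta/2\pi\hbar}$. It commutes with $\fn_\Delta$, $Z$ and $\Pi_\gamma$, and $(y-t)R_t=R_ty$. Put
$$
A_{\gamma,m,m'}(t)=\big\langle\Pi_\gamma R_tZ^m\hat\eta,\;Z^{m'}\hat\xi\big\rangle.
$$
Apply Lem.\ref{lem:step} in the realization where $t$ is subtracted from the transport operators, so that $W$ becomes $e^{-t}W$. Take $\eta_\gamma=\Pi_\gamma R_t\sum_ms_{\gamma,m}Z^m\hat\eta$ and $\zeta=Z^{m'}\hat\xi$, for finitely supported scalars $s_{\gamma,m}$. By \eqref{eq:translates},
$$
\Big|\sum_{\gamma,m}s_{\gamma,m}A_{\gamma,m,m'}(t)\Big|\le Ce^{-t/2}\Big(\sum_{\gamma,m}|s_{\gamma,m}|^2\Big)^{1/2},
$$
with $C$ independent of $t$, $m'$ and $M$. Hence $\sum_{\gamma,m,m'}|A_{\gamma,m,m'}(t)|^2\le C^2Me^{-t}$ for every real $t$.

\emph{Step 3: symmetry and Fourier inversion.} We have
$$
\overline{A_{\gamma,m,m'}(t)}=\big\langle\Pi_\gamma^{-1}R_{-t}Z^{m'}\hat\xi,\;Z^m\hat\eta\big\rangle.
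$$
Step 2, applied to the inverse lifts with $\xi$ and $\eta$ exchanged, gives the same bound with $e^t$ in place of $e^{-t}$. Therefore
\begin{equation}\label{eq:decay}
\|A(t)\|_{\ell^2}\le C'\sqrt M\,e^{-|t|/2}.
\end{equation}
Now $A_{\gamma,m,m'}$ is the Fourier transform of the continuous integrable function
$$
\theta\mapsto e^{-2\theta^2}\langle\Pi_\gamma(\theta)Z^m\eta,Z^{m'}\xi\rangle.
$$
Inversion at $\theta=0$ gives
$$
\langle\Pi_\gamma(0)Z^m\eta,Z^{m'}\xi\rangle=\frac1{4\pi^2\hbar}\int_\RR A_{\gamma,m,m'}(t)\,dt.
$$
Minkowski's inequality and \eqref{eq:decay} yield \eqref{eq:coeff}.
\end{proof}

\subsection{Finishing the proof of the main theorem}

Taking $H=0$ in Prop.\ref{prop:coeff} gives the square summability in part (1), for every triangulation $\Delta$.

For $\eta\in\cD_\Delta$, consider the map $\xi\mapsto\sum_\gamma\langle\xi,\pi(\gamma)\eta\rangle e_\gamma$ into $\ell^2(\Gamma,\sigma)$, on its maximal domain. It is closed and $\Gamma$-equivariant. It is densely defined because its domain contains $\cD_\Delta$. The partial isometry in its polar decomposition embeds the closed span of $\pi(\Gamma)\eta$ in $\ell^2(\Gamma,\sigma)$. A weighted direct sum of countably many such partial isometries is a bounded injective intertwiner $\cH_\lambda\to\ell^2(\Gamma,\sigma)\otimes\ell^2(\mathbb N)$. Its polar part is the required embedding. This proves (1).

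Let $\mathcal M$ be the von Neumann algebra generated by the twisted regular representation. It has a canonical trace, and $L^2(\mathcal M)=\ell^2(\Gamma,\sigma)$. By (1), $\cH_\lambda$ is the space of square summable row vectors $\zeta$ over $L^2(\mathcal M)$ with $\zeta P=\zeta$, for some projection $P\in\mathcal M\,\bar\otimes\,B(\ell^2(\mathbb N))$. Its von Neumann dimension is ${\rm Tr}\,P$.

Suppose that ${\rm rank}\,G\ge2$, and take $\delta\ne0$ from Lem.\ref{lem:height}. Let $\eta\in\cD_\Delta$ be a unit vector, and let $X$ be the matrix with rows $\eta,Z\eta,\dots,Z^{M-1}\eta$. The Fourier coefficients of the entries of $XX^*$ are the numbers $\langle\pi(\gamma)Z^m\eta,Z^{m'}\eta\rangle$. So \eqref{eq:coeff} says that $\|XX^*\|_2^2\le CM$. Since $\|X^*X\|_2=\|XX^*\|_2$,
$$
M={\rm Tr}(X^*XP)\le\|X^*X\|_2\,\|P\|_2\le(CM\,{\rm Tr}\,P)^{1/2}.
$$
As $M$ is arbitrary, ${\rm Tr}\,P=\infty$.

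An element of $\Gamma$ with a finite conjugacy class commutes with a nonzero power of every Dehn twist. It therefore fixes the isotopy class of every simple closed curve. For $(g,n)\ne(1,1)$, only the identity of the pure mapping class group does so \cite[\S3.4]{FM}. Hence $\mathcal M$ is a ${\rm II}_1$ factor. Separable modules over such a factor are classified by their dimension \cite{GHJ}, so $\cH_\lambda\cong\ell^2(\Gamma,\sigma)\otimes\ell^2(\mathbb N)$. This proves Thm.\ref{thm:main}. \qed

\begin{proof}[Proof of Corollary \ref{cor:main}]
Projective equivalence preserves the class of the cocycle, and cohomologous cocycles have projectively equivalent regular representations. This gives (1). The commutant is $\mathcal M^{\rm op}\,\bar\otimes\,B(\ell^2(\mathbb N))$, which gives (2). On an infinite cyclic subgroup $\sigma$ is a coboundary, and $\ell^2(\Gamma,\sigma)$ restricts to a multiple of the regular representation. This gives (3). Finally, the unitary $e_\gamma\otimes\bar\zeta\mapsto e_\gamma\otimes\overline{\pi(\gamma)^{-1}\zeta}$ carries $\ell^2(\Gamma,\sigma)\otimes\overline{\cH}_\lambda$ to a multiple of $\ell^2(\Gamma)$. This gives (4).
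\end{proof}

\end{document}
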